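\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cyc}{\mathcal{C}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\inr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{An Alexandrov Theorem for Soap-Bubble Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Alexandrov's soap-bubble theorem to equilibrium clusters with any number of bubbles, in Euclidean space, hyperbolic space and the hemisphere, in every dimension. We bound the measure of the triple junctions sharply in terms of the pressures, perimeters and volumes of the cells, and show that equality holds precisely when every interface is spherical. Moreover, we prove that if the interior walls of a cluster without tunnels are spherical, then so are its outer walls. Neither minimality, stability nor symmetry is assumed.
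\end{abstract}

\section{Introduction}

Let $(M,g)$ denote Euclidean space $\R^n$, hyperbolic space $\HH^n$ or the open hemisphere $\Sph^n_+$, where $n\ge2$, and let $K\in\{0,-1,1\}$ be its curvature. Let $r$ denote the distance to a fixed point (the pole, in the case of $\Sph^n_+$), and set
\[
V:=1,\qquad V:=\cosh r,\qquad V:=\cos r
\]
in the three cases respectively. We write $\calH^d$ for the $d$-dimensional Hausdorff measure, and omit the measure from an integral when the domain determines it.

Alexandrov's theorem \cite{Al} asserts that a single bubble in equilibrium, namely a closed embedded hypersurface of constant mean curvature in $M$, is a round sphere. In this work we study the corresponding statement for several bubbles.

A \emph{stationary cluster} $\Omega=(\Omega_0,\dots,\Omega_k)$ consists of bounded cells $\Omega_1,\dots,\Omega_k$ and an exterior cell $\Omega_0$ which obey the laws of Plateau and Laplace. That is, the interfaces $\Sigma_{ij}$ meet in threes at $120^\circ$ along a codimension-two set $\Sigma^2$, and $\Sigma_{ij}$ has constant mean curvature $\lambda_i-\lambda_j$. Here $\lambda_i$ is the pressure in $\Omega_i$, and $\lambda_0=0$. Arbitrary singularities are allowed on a set of dimension less than $n-2$, so the class includes all isoperimetric minimizing clusters in $\R^n$ and $\HH^n$ (see Section \ref{sec:prelim}). An interface is called \emph{spherical} if it is totally umbilic; in particular, flat interfaces are spherical. A cluster is called spherical if all of its interfaces are.

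Standard bubbles are spherical. However, stationary clusters need not be spherical even for $k=2$, as the torus bubbles of \cite{HS} show, and Sullivan's computer experiments (see \cite{SM}) indicate that minimizers need not be spherical once $k$ is large. This raises the following:

\begin{question*}
Which stationary clusters are spherical?
\end{question*}

Our first result shows that a single numerical identity decides the matter.

\begin{theorem}[Sharp Junction Inequality]\label{thm:main}
For all $n\ge2$ and $k\ge1$, every stationary cluster in $M$ satisfies
\begin{equation}\label{eq:main}
\frac{\sqrt3}{2}\int_{\Sigma^2}V\,d\calH^{n-2}\le\sum_{i=1}^k\left(\lambda_i\int_{\partial\Omega_i}V-\frac{n}{n-1}\,\lambda_i^2\int_{\Omega_i}V\right).
\end{equation}
Equality holds if and only if the cluster is spherical.
\end{theorem}

When $k=1$ both sides vanish by Minkowski's formula, and we recover Alexandrov's theorem. Maximizing the right-hand side over $\lambda_i$ gives an explicit bound on the singular set. We write $P(\Omega_i):=\calH^{n-1}(\partial\Omega_i)$.

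\begin{corollary}\label{cor:size}
Every stationary cluster in $\R^n$, and in particular every minimizing one, satisfies
\[
\calH^{n-2}(\Sigma^2)\le\frac{n-1}{2\sqrt3\,n}\sum_{i=1}^k\frac{P(\Omega_i)^2}{|\Omega_i|}.
\]
\end{corollary}

The interfaces $\Sigma_{ij}$ with $i,j\ge1$ are the \emph{interior walls} of the cluster. We say that $\Omega$ has \emph{no tunnels} if the region $M\setminus\overline{\Omega_0}$ which it occupies has first Betti number zero. Our second result is that the outer walls can then never be the only non-spherical ones.

\begin{theorem}[Alexandrov Theorem for Clusters]\label{thm:alex}
If a stationary cluster in $M$ has no tunnels and its interior walls are spherical, then it is spherical.
\end{theorem}

Nothing is assumed about the outer walls, nor about the shape of the boundaries of the interior ones. Two disjoint convex sets can only touch along a totally geodesic hypersurface, and so we obtain:

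\begin{corollary}\label{cor:convex}
A stationary cluster with no tunnels whose bounded cells are convex is spherical, whatever the dimension and the number of cells.
\end{corollary}

These results characterize sphericity, but they do not identify minimizers. In particular, they do not settle the multi-bubble conjecture in $\HH^n$, which remains open.

\subsection{Previously Known and Related Results}

We refer to \cite{Mi} for a survey of the multi-bubble problem.

\begin{itemize}
\item For a single bubble, Alexandrov's proof uses moving planes. Reilly \cite{Re} found a proof by an integral formula, and the weight $V$ appears in the Heintze--Karcher inequality of Brendle \cite{Br} and in the Reilly formula of Qiu--Xia \cite{QX}. Analogues for a drop resting on a fixed support are due to Wente \cite{We} for a plane and to Wang--Xia \cite{WX} inside a ball. Our argument belongs to this tradition.

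\item For minimizing clusters with few cells, the picture is now nearly complete. Milman and Neeman solved the Gaussian problem \cite{MN1}, and proved that minimizers in $\R^n$ and $\Sph^n$ are spherical when $k\le n$ \cite{MN2}. Sullivan's conjecture that standard bubbles are the minimizers in these spaces for all $k\le n+1$ has recently been proved, see Wang \cite{W1,W2}, Xu \cite{Xu} and Lu--Wang--Wang--Xia--Zhang \cite{LW}. In $\HH^n$, standard bubbles are known to be stable for $n\ge3$ \cite{MX}, and to be minimizing when $k=2$ (see \cite{W1} and the references therein) and when $(n,k)=(2,3)$ \cite{W3}. The proofs of minimality all restrict the number of cells.

\item Much less is known for clusters which are merely stationary. De Rosa and Tione \cite{DT} classified stationary double bubbles in $\R^n$ and triple bubbles in $\R^3$ with convex cells. They need neither our regularity assumptions nor the absence of tunnels, while Corollary \ref{cor:convex} allows all $n$ and $k$. Local finiteness of $\calH^{n-2}(\Sigma^2)$ for minimizers was obtained, with no explicit bound, by Colombo--Edelen--Spolaor \cite{CES}, building on Naber--Valtorta \cite{NV}.

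\item In the plane, Moukarzel \cite{Mo} showed that equilibrium foams are sections of Voronoi-type diagrams. This is an instance of the Maxwell--Cremona lifting of a stressed framework, whose continuous version is Airy's stress function. The potential $U$ below plays the role of this lifting in higher dimensions.
\end{itemize}

\subsection{Outline of Proof}

Let $M=\R^n$ for this sketch. Set $\kappa_i:=\lambda_i/(n-1)$, let $\kappa$ denote the function equal to $\kappa_i$ on $\Omega_i$, and let $\mu$ denote the area measure of the interfaces. The cells of a standard bubble are the regions where one of $k+1$ paraboloids is largest, and the maximum $U$ of these paraboloids satisfies
\begin{equation}\label{eq:intro}
\Delta U=\mu-n\kappa .
\end{equation}
For a general cluster we take (\ref{eq:intro}) as the definition of $U$. The traceless tensor $T=\nabla^2U+\kappa g$ then measures the failure of $U$ to be a paraboloid in each cell.

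Applying Reilly's formula to a single cell produces a boundary term involving the second fundamental form, which has no sign. The point of using one function $U$ for all of the cells, the exterior one included, is that these terms cancel across each interface. Tangential derivatives of $U$ integrate to a term on $\Sigma^2$ which depends only on the $120^\circ$ angles, and normal derivatives are removed by Green's formula. We find that the difference between the two sides of (\ref{eq:main}) is exactly $\int|T|^2$.

For Theorem \ref{thm:alex}, we rewrite this difference as an integral over $\Sigma^2$ alone. We then assign an arbitrary paraboloid to each cell, and show that the integral is unchanged if its integrand is replaced by a $2\times2$ determinant which records the errors that these paraboloids make on the three sheets. The determinant vanishes as soon as there is no error on one sheet, and every junction contains an interior wall.

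The paper is organized as follows. Section \ref{sec:model} describes the model functions, and Section \ref{sec:prelim} contains the definitions and a cutoff lemma. In Section \ref{sec:potential} we construct $U$, and in Section \ref{sec:identity} we derive a local integral identity. Section \ref{sec:proof} proves the inequality, and Section \ref{sec:rigidity} proves Theorem \ref{thm:alex} and completes the equality case. We end with some remarks in Section \ref{sec:conclude}. Throughout, $m:=n-1$.

\section{Model Functions}\label{sec:model}

Let $X$ denote the vector-field $r\nabla r$, $\sinh r\,\nabla r$ or $\sin r\,\nabla r$, according to whether $K=0$, $-1$ or $1$. Then
\begin{equation}\label{eq:XV}
\nabla X=V\,\mathrm{Id},\qquad\nabla V=-KX,\qquad\nabla^2V+KVg=0 .
\end{equation}

Let $\Q$ denote the space of functions $u$ on $M$ such that
\begin{equation}\label{eq:Q}
\nabla^2u+Kug=-\kappa(u)\,g
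\end{equation}
for some constant $\kappa(u)$. On $\R^n$ these are the functions $-\frac{\kappa(u)}2|x|^2+\inr bx+c$. On $\HH^n$ and $\Sph^n_+$ they are the restrictions of affine functions of the ambient space $\R^{n,1}$ or $\R^{n+1}$. Thus $\dim\Q=n+2$. By ODE uniqueness along curves, a solution of (\ref{eq:Q}) on a connected open set is determined by $\kappa(u)$ and by its value and gradient at one point. Consequently, these data may be prescribed arbitrarily, and every such local solution is the restriction of an element of $\Q$.

\begin{lemma}\label{lem:umbilic}
Let $S$ be a connected hypersurface with unit normal $\n$, and let $c\in\R$. Then $\nabla_\tau\n=c\tau$ for all tangent vectors $\tau$ if and only if there exists $q\in\Q$ with $\kappa(q)=-c$ such that $q=0$ and $\nabla q=\n$ on $S$.
\end{lemma}

\begin{proof}
Given $q$, we have $\nabla_\tau\n=\nabla_\tau\nabla q=c\tau$. Conversely, choose $q\in\Q$ with $\kappa(q)=-c$ so that $q=0$ and $\nabla q=\n$ at one point of $S$. Along $S$,
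\[
\nabla_\tau q=\inr{\nabla q-\n}{\tau},\qquad\nabla_\tau(\nabla q-\n)=-Kq\,\tau .
\]
This is a homogeneous linear system for $(q,\nabla q-\n)$, so both vanish on $S$.
\end{proof}

With each $u\in\Q$ we associate the vector-field
\[
Y_u:=V\nabla u+(\kappa(u)+Ku)X .
\]
By (\ref{eq:XV}) and (\ref{eq:Q}), for any vector $a$,
\begin{equation}\label{eq:Killing}
\nabla_aY_u=K\big(\inr a{\nabla u}X-\inr aX\nabla u\big)=\frac KV\big(\inr a{Y_u}X-\inr aXY_u\big).
\end{equation}
In particular, $Y_u$ is a Killing field.

\section{Definitions and Technical Preliminaries}\label{sec:prelim}

\begin{definition}[Stationary Cluster]\label{def:cluster}
Let $\Omega_0,\dots,\Omega_k$ be disjoint non-empty open subsets of $M$, each having finitely many components, with $\Omega_1,\dots,\Omega_k$ relatively compact. Assume that $\Sigma:=M\setminus\bigcup_i\Omega_i$ is compact, equals $\bigcup_i\partial\Omega_i$, and is the disjoint union of sets $\Sigma^1$, $\Sigma^2$ and $\Sigma^*$. We call $\Omega$ a stationary cluster if:
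\begin{enumerate}
\item Near each point of $\Sigma^1$, the set $\Sigma$ is a smooth hypersurface separating two distinct cells. We write $\Sigma_{ij}$ for the part of $\Sigma^1$ between $\Omega_i$ and $\Omega_j$, and $\n_{ij}$ for its unit normal pointing into $\Omega_j$.
\item Near each point of $\Sigma^2$, a smooth diffeomorphism carries $\Sigma$ onto three half-hyperplanes with common boundary $\Sigma^2$. The three sheets meet at $120^\circ$ and separate three distinct cells.
\item $\Sigma^*$ is compact and has Hausdorff dimension less than $n-2$ (it is empty if $n=2$). Moreover, $\calH^{n-1}(\Sigma\cap B(x,\rho))\le\Lambda\rho^{n-1}$ for some $\Lambda$ and all $x$ and $\rho$.
\item There are constants $\lambda_i$, with $\lambda_0=0$, such that $\dv_\Sigma\n_{ij}=\lambda_i-\lambda_j$ on $\Sigma_{ij}$.
\end{enumerate}
\end{definition}

\begin{remark}
A cluster minimizing perimeter for prescribed volumes in $\R^n$ or $\HH^n$ is bounded and satisfies (1)--(4), with $\dim\Sigma^*\le n-3$. This is the regularity theory of Almgren, Taylor, White and Colombo--Edelen--Spolaor \cite{CES}, as collected in \cite[Section 2]{MN2}. Its cells also have finitely many components. Indeed, a component $D$ of small volume may be given to the neighboring cell with which it shares the most area. This saves at least $P(D)/k$, while by Almgren's lemma \cite[Theorem 29.14]{Ma} restoring the volumes costs $O(|D|)$. The isoperimetric inequality then bounds $|D|$ from below.
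\end{remark}

As in the outline, set $\kappa_i:=\lambda_i/m$, let $\kappa:=\kappa_i$ on $\Omega_i$, and let $\mu$ be the restriction of $\calH^{n-1}$ to $\Sigma$. We write $\kappa_{ij}:=\kappa_i-\kappa_j$. On $\Sigma_{ij}$ we abbreviate $\n=\n_{ij}$ and $H=m\kappa_{ij}$.

At a point of $\Sigma^2$ where $\Omega_i,\Omega_j,\Omega_l$ meet, let $\nu_{ij}=\nu_{ji}$ denote the outward unit conormal of $\Sigma_{ij}$, and let $\cyc:=\{(i,j),(j,l),(l,i)\}$. Orient the plane normal to $\Sigma^2$ so that the three cells appear counterclockwise in this order. For two vectors $a,b$, let $\det(a,b)$ denote the determinant of their projections onto this plane. Each of the three pairs $(\n_{ij},\nu_{ij})$, $(\n_{jl},\nu_{jl})$, $(\n_{li},\nu_{li})$ is a positive orthonormal basis of it, and
\begin{equation}\label{eq:120}
\sum_\cyc\n_{ij}=\sum_\cyc\nu_{ij}=0,\qquad\det(\n_{ij},\n_{jl})=\frac{\sqrt3}2 .
\end{equation}

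\subsection{Cutoff Functions}

Assume that $\Sigma^*\neq\emptyset$, and fix $s$ with $\dim\Sigma^*<s<n-2$. The following construction is due to Harvey and Polking \cite{HP}.

\begin{lemma}\label{lem:cutoff}
For every $\epsilon>0$ there are finitely many smooth functions $\theta_a\ge0$, supported in balls $B(x_a,Cr_a)$ with $x_a\in\Sigma^*$, such that
\[
\sum_ar_a^s\le\epsilon,\qquad|\nabla^j\theta_a|\le Cr_a^{-j}\quad(j=0,1,2),
\]
and such that $\eta_\epsilon:=1-\sum_a\theta_a$ takes values in $[0,1]$ and vanishes near $\Sigma^*$. The constant $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
In a global chart, cover $\Sigma^*$ by finitely many non-overlapping dyadic cubes $Q_a$, each meeting $\Sigma^*$, whose sides $r_1\ge r_2\ge\dots$ satisfy $\sum r_a^s\le\epsilon$. Let $0\le\psi_a\le1$ be a standard bump function equal to $1$ near $Q_a$ and supported in $2Q_a$. Set $\theta_a:=\psi_a\prod_{b<a}(1-\psi_b)$, so that $\eta_\epsilon=\prod_a(1-\psi_a)$. A point lies in a bounded number of doubled cubes of each dyadic size. Hence $\sum_{b\le a}|\nabla^j\psi_b|\le Cr_a^{-j}$ for $j=1,2$, and the bounds follow.
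\end{proof}

As $\epsilon\to0$ we have $\eta_\epsilon\to1$ pointwise outside $\Sigma^*$. In addition, $\int_M|\nabla\eta_\epsilon|\to0$ and $\int_\Sigma|\nabla\eta_\epsilon|\le C\sum r_a^{n-2}\to0$. The set $\Sigma^*$ may therefore be ignored when applying the divergence theorem to a bounded field with bounded divergence. In particular, for any smooth vector-field $Z$ on $M$ and $i\ge1$,
\begin{equation}\label{eq:stokes}
\int_{\Omega_i}\dv Z=\sum_{j\ne i}\int_{\Sigma_{ij}}\inr Z{\n_{ij}},\qquad\int_\Sigma\dv_\Sigma Z=\int_\Sigma H\inr Z\n ,
\end{equation}
where the terms on $\Sigma^2$ in the second formula cancel by (\ref{eq:120}) before we pass to the limit. Taking $Z=X$ gives Minkowski's formula
\begin{equation}\label{eq:mink}
\int_\Sigma V=n\int_M\kappa V .
\end{equation}

\section{The Potential of a Cluster}\label{sec:potential}

Call a function $F$, defined near a point of $M\setminus\Sigma^*$, \emph{admissible} if it is continuous, its restriction $F_i$ to each cell is smooth up to the boundary, and
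\[
\nabla F_j-\nabla F_i=\n_{ij}\quad\text{on }\Sigma_{ij}.
\]
The distributional Laplacian of such a function is the sum of $\mu$ and a bounded function.

\begin{lemma}\label{lem:admissible}
An admissible function exists near every point of $M\setminus\Sigma^*$.
\end{lemma}

\begin{proof}
Near a point of $\Sigma^1$, take half the distance to $\Sigma$. Near a point of $\Sigma^2$, extend the three sheets smoothly, and let $d_{ij}$ be the signed distances to the extensions, with $\nabla d_{ij}=\n_{ij}$ on $\Sigma_{ij}$. By (\ref{eq:120}), the function $h:=\sum_\cyc d_{ij}$ and its gradient vanish on $\Sigma^2$.

Use $x=d_{ij}$ and $y=d_{jl}$ as two of the local coordinates, so that $\Sigma^2=\{x=y=0\}$. By Taylor's theorem, $h$ is a combination of $x^2$, $xy$ and $y^2$ with smooth coefficients. So is $d_{li}^2=(h-x-y)^2$, with the coefficient of $xy$ equal to $2$ on $\Sigma^2$. Solving for $xy$, we get $h=\sum_\cyc a_{ij}d_{ij}^2$ with smooth $a_{ij}$. The functions $f_{ij}:=d_{ij}-a_{ij}d_{ij}^2$ sum to zero, and we may take $F_i=0$, $F_j=f_{ij}$ and $F_l=f_{ij}+f_{jl}$.
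\end{proof}

\begin{proposition}\label{prop:U}
There is a solution $U$ of
\begin{equation}\label{eq:U}
\Delta U+nKU=\mu-n\kappa
\end{equation}
with the following properties.
\begin{enumerate}
\item If $K=0$ then $|\nabla U|=O(r^{1-n})$ as $r\to\infty$. If $K=-1$ then $|U|+|\nabla U|=O(e^{-nr})$. If $K=1$ then $U$ is smooth up to the equator and vanishes there.
\item For all $n<p<\infty$ we have $U\in W^{1,p}_{\rm loc}$, and hence $U\in C^{0,1-n/p}_{\rm loc}$.
\item $U$ is smooth in each cell. Near each point of $M\setminus\Sigma^*$, it is the sum of an admissible function and a function which lies in $W^{2,p}$ for all $p<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The right-hand side of (\ref{eq:U}) is a compactly supported measure. For $K\le0$, integrate it against the fundamental solution of $\Delta+nK$, which has the decay stated in (1). For $K=1$, solve the Dirichlet problem. Its kernel is spanned by $V$, so it is solvable by (\ref{eq:mink}).

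Let $U_0$ be the potential of $\mu$ for the Dirichlet Laplacian of a ball containing $\Sigma$. Then $|\nabla U_0(x)|\le C\int d(x,y)^{-m}d\mu(y)$. Choose $\delta>0$ with $\delta(p-1)<1$. The bound $\mu(B(x,\rho))\le\Lambda\rho^m$ shows that $\int d(x,y)^{\delta-m}d\mu(y)$ is bounded, so H\"older's inequality gives
\[
|\nabla U_0(x)|^p\le C\int d(x,y)^{-m-\delta(p-1)}\,d\mu(y).
\]
The right-hand side is locally integrable in $x$. Thus $U_0\in W^{1,p}$, and (2) follows by elliptic regularity because $(\Delta+nK)(U-U_0)$ is bounded. In the same way, if $F$ is admissible then $\Delta(U-F)$ is bounded, which gives (3).
\end{proof}

On $M\setminus\Sigma$ we define the traceless symmetric tensor
\[
T:=\nabla^2U+(KU+\kappa)g .
\]

\begin{lemma}\label{lem:T0}
If $T\equiv0$ then the cluster is spherical.
\end{lemma}

\begin{proof}
On each component of $\Omega_i$, the function $U$ agrees with some $u_i\in\Q$ with $\kappa(u_i)=\kappa_i$. By Proposition \ref{prop:U}(3), near a point of $\Sigma_{ij}$ the difference $q=u_j-u_i$ satisfies $q=0$ and $\nabla q=\n_{ij}$ on $\Sigma_{ij}$. Now apply Lemma \ref{lem:umbilic}.
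\end{proof}

\section{The Integral Identity}\label{sec:identity}

For a symmetric $2$-tensor $B$, write $\hat B:=(\tr B)g-B$. For a smooth function $\zeta$, set $A=A_\zeta:=\nabla^2\zeta+K\zeta g$. Since $\mathrm{Ric}=mKg$, the tensor $\hat A$ is divergence-free. On $\Sigma^1$ we have
\begin{equation}\label{eq:Ann}
\hat A(\n,\n)=\dv_\Sigma\nabla\zeta+mK\zeta=\Delta_\Sigma\zeta+H\partial_\n\zeta+mK\zeta .
\end{equation}

The next lemma is a Reilly-type formula which holds across the interfaces.

\begin{lemma}\label{lem:reilly}
Let $F$ be admissible on an open set, and let $\zeta$ be smooth with compact support in that set. Let $B:=\nabla^2F+KFg$ in each cell, and let $\pi:=\frac12(\partial_\n F_i+\partial_\n F_j)$ on $\Sigma_{ij}$. Then
\begin{equation}\label{eq:reilly}
\begin{aligned}
\int_{M\setminus\Sigma}\zeta\big((\tr B)^2-|B|^2\big)={}&\int_M\big(mKF^2\tr A-\hat A(\nabla F,\nabla F)\big)+\frac{\sqrt3}2\int_{\Sigma^2}\zeta\\
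&-2\int_\Sigma\big(F\hat A(\n,\n)+H(\zeta\pi-F\partial_\n\zeta)\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
In each cell, set $\Xi:=\hat B(\zeta\nabla F-F\nabla\zeta)+F\hat A\nabla F$. The tensors $\hat A$ and $\hat B$ are divergence-free, $\inr{\hat B}A=\inr{\hat A}B$, and $\tr\hat A=m\tr A$. Hence
\begin{equation}\label{eq:Xi}
\zeta\big((\tr B)^2-|B|^2\big)=\zeta\inr{\hat B}B=\dv\Xi-\hat A(\nabla F,\nabla F)+mKF^2\tr A .
\end{equation}
Integrating over all cells leaves the term $\inr{\Xi_i-\Xi_j}\n$ on $\Sigma_{ij}$, which we now compute.

As in (\ref{eq:Ann}), $\hat B_i(\n,\n)=\Delta_\Sigma F+H\partial_\n F_i+mKF$, and similarly for $j$. For a tangent vector $\tau$ we have $(B_j-B_i)(\tau,\n)=\inr{\nabla_\tau\n}\n=0$. It follows that there is a vector-field $\beta$ along $\Sigma_{ij}$ with
\[
\hat B_i\n=\beta-\tfrac H2\n,\qquad\hat B_j\n=\beta+\tfrac H2\n,\qquad\inr\beta\n=\Delta_\Sigma F+H\pi+mKF .
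\]
Using $\nabla F_j-\nabla F_i=\n$ and then (\ref{eq:Ann}), we obtain
\begin{align*}
\inr{\Xi_i-\Xi_j}\n&=-\zeta\inr\beta\n-H(\zeta\pi-F\partial_\n\zeta)-F\hat A(\n,\n)\\
&=(F\Delta_\Sigma\zeta-\zeta\Delta_\Sigma F)-2F\hat A(\n,\n)-2H(\zeta\pi-F\partial_\n\zeta).
\end{align*}
By Green's formula on the sheets,
\[
\int_\Sigma(F\Delta_\Sigma\zeta-\zeta\Delta_\Sigma F)=\int_{\Sigma^2}\sum_\cyc\big(F\partial_{\nu_{ij}}\zeta-\zeta\,\partial_{\nu_{ij}}F\big).
\]
The first sum vanishes by (\ref{eq:120}). For the second, use $F_j$ on the sheets $\Sigma_{ij}$ and $\Sigma_{jl}$, and use $\nabla F_l=\nabla F_j+\n_{jl}$ on $\Sigma_{li}$. This gives
\[
\sum_\cyc\partial_{\nu_{ij}}F=\inr{\n_{jl}}{\nu_{li}}=\det(\n_{li},\n_{jl})=-\frac{\sqrt3}2 ,
\]
and (\ref{eq:reilly}) follows.
\end{proof}

\begin{proposition}\label{prop:local}
For every $\zeta\in C_c^\infty(M\setminus\Sigma^*)$,
\begin{equation}\label{eq:local}
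\int_{M\setminus\Sigma}\zeta|T|^2+\frac{\sqrt3}2\int_{\Sigma^2}\zeta=m\sum_i\kappa_i\int_{\partial\Omega_i}\zeta-nm\int_M\kappa^2\zeta+R(\zeta),
\end{equation}
where
\[
R(\zeta):=\int_M\big(\hat A(\nabla U,\nabla U)-m(KU+2\kappa)U\tr A\big)+2\int_\Sigma U\hat A(\n,\n).
\]
If $K=1$, the same holds for $\zeta$ which vanishes near $\Sigma^*$ and equals $V$ near the equator.
\end{proposition}

\begin{proof}
Both sides of (\ref{eq:reilly}) are continuous under perturbations of $F$ in $W^{2,p}$ for $p>n$, as such perturbations are small in $C^1$. By Proposition \ref{prop:U}(3), smooth approximation and a partition of unity, (\ref{eq:reilly}) therefore holds for $F=U$. In the additional case $K=1$, the field $\Xi$ in (\ref{eq:Xi}) vanishes on the equator because $U$ and $V$ do, so there is no further boundary term.

For $F=U$ we have $B=T-\kappa g$, and so $(\tr B)^2-|B|^2=nm\kappa^2-|T|^2$. On $\Sigma_{ij}$ we have $\pi=\partial_\n U_i+\frac12$, and $\zeta\pi-U\partial_\n\zeta$ changes sign when $i$ and $j$ are exchanged. By Green's formula in the bounded cells and (\ref{eq:U}),
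\begin{align*}
\int_\Sigma H(\zeta\pi-U\partial_\n\zeta)&=m\sum_i\kappa_i\left(\frac12\int_{\partial\Omega_i}\zeta+\int_{\Omega_i}(\zeta\Delta U-U\Delta\zeta)\right)\\
&=\frac m2\sum_i\kappa_i\int_{\partial\Omega_i}\zeta-nm\int_M\kappa^2\zeta-m\int_M\kappa U\tr A .
\end{align*}
Substituting into (\ref{eq:reilly}) yields (\ref{eq:local}).
\end{proof}

\section{Proof of the Junction Inequality}\label{sec:proof}

\begin{theorem}\label{thm:identity}
Every stationary cluster satisfies $\calH^{n-2}(\Sigma^2)<\infty$ and
\begin{equation}\label{eq:identity}
\int_{M\setminus\Sigma}V|T|^2+\frac{\sqrt3}2\int_{\Sigma^2}V=m\sum_i\kappa_i\int_{\partial\Omega_i}V-nm\int_M\kappa^2V .
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{eq:XV}) we have $A_V=0$, so it remains to justify taking $\zeta=V$ in (\ref{eq:local}). For large $L$, let $\chi_L$ be a standard radial cutoff function which falls from $1$ to $0$ on $\{L\le r\le2L\}$ if $K=0$, and on $\{L\le r\le L+1\}$ if $K=-1$. If $K=1$, let $\chi_L:=1$. We take
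\[
\zeta:=V\chi_L\eta_\epsilon=V\chi_L-\sum_aV\theta_a ,
\]
with $\eta_\epsilon:=1$ if $\Sigma^*=\emptyset$. Since $R$ is linear, we may estimate the terms separately.

The tensor $A_{V\chi_L}$ is supported in the annulus, which lies in $\Omega_0$. By Proposition \ref{prop:U}(1), $R(V\chi_L)=O(L^{-2}L^{2-2n}L^n)$ if $K=0$, and $R(V\chi_L)=O(e^Le^{-2nL}e^{mL})$ if $K=-1$. In both cases it tends to $0$ as $L\to\infty$, and it vanishes if $K=1$.

Now let $A=A_{V\theta_a}$, so that $|A|\le Cr_a^{-2}$. Choose $p>n$ so large that $n-2-2n/p\ge s$. By Proposition \ref{prop:U}(2) and H\"older's inequality, the volume integral in $R(V\theta_a)$ is $O(r_a^{n-2-2n/p})$. We split the surface integral as
\[
\int_\Sigma\big(U-U(x_a)\big)\hat A(\n,\n)+U(x_a)\int_\Sigma\hat A(\n,\n).
\]
The first term is $O(r_a^{1-n/p}\,r_a^{-2}\,r_a^{n-1})$, by the H\"older continuity of $U$. For the second we use stationarity: by (\ref{eq:Ann}) and (\ref{eq:stokes}),
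\[
\int_\Sigma\hat A(\n,\n)=\int_\Sigma\big(H\partial_\n(V\theta_a)+mKV\theta_a\big)=O(r_a^{n-2}).
\]
Hence $\sum_a|R(V\theta_a)|\le C\sum_ar_a^s\le C\epsilon$.

As $\epsilon\to0$ and $L\to\infty$, the right-hand side of (\ref{eq:local}) therefore converges to that of (\ref{eq:identity}). We have $0\le\zeta\le V$ and $\zeta\to V$ outside $\Sigma^*$. Fatou's lemma shows that both terms on the left of (\ref{eq:identity}) are finite, and the identity follows by dominated convergence.
\end{proof}

Since $\lambda_i=m\kappa_i$, the right-hand sides of (\ref{eq:identity}) and (\ref{eq:main}) coincide. This proves (\ref{eq:main}). If equality holds then $T\equiv0$, and the cluster is spherical by Lemma \ref{lem:T0}. The converse is proved in the next section.

\begin{proof}[Proof of Corollary \ref{cor:size}]
Apply $\lambda P-\frac nm\lambda^2v\le\frac m{4n}\frac{P^2}v$ to each term of (\ref{eq:main}).
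\end{proof}

\section{Rigidity}\label{sec:rigidity}

In this section we regard each component of a cell as a separate cell, with the same pressure. There are still finitely many cells, and $U$ and $T$ do not change.

Our first step is to move the entire identity (\ref{eq:identity}) to the junctions. On $\Sigma_{ij}$, set
\[
z_{ij}:=V\n_{ij}-\kappa_{ij}X ,
\]
and note that $\sum_\cyc z_{ij}=0$ on $\Sigma^2$.

\begin{lemma}\label{lem:junction}
We have
\[
\int_{M\setminus\Sigma}V|T|^2=-\int_{\Sigma^2}\frac{\det(z_{ij},z_{jl})}V .
\]
\end{lemma}

\begin{proof}
The tangential part $X^\top$ of $X$ satisfies $\dv_\Sigma X^\top=m(V-\kappa_{ij}\inr X{\n_{ij}})$ on $\Sigma_{ij}$. Multiply by $\kappa_i+\kappa_j$, integrate, and sum over $i<j$. Since $\calH^{n-2}(\Sigma^2)<\infty$, the divergence theorem and (\ref{eq:stokes}) give
\[
\int_{\Sigma^2}\sum_\cyc(\kappa_i+\kappa_j)\inr X{\nu_{ij}}=m\sum_i\kappa_i\int_{\partial\Omega_i}V-nm\sum_i\kappa_i^2\int_{\Omega_i}V .
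\]
This is the right-hand side of (\ref{eq:identity}). On the other hand, by (\ref{eq:120}),
\begin{align*}
\sum_\cyc(\kappa_i+\kappa_j)\inr X{\nu_{ij}}&=\kappa_{jl}\inr X{\nu_{ij}}-\kappa_{ij}\inr X{\nu_{jl}},\\
\det(z_{ij},z_{jl})&=\frac{\sqrt3}2V^2-V\big(\kappa_{jl}\inr X{\nu_{ij}}-\kappa_{ij}\inr X{\nu_{jl}}\big).
\end{align*}
The assertion now follows from (\ref{eq:identity}).
\end{proof}

Next, choose \emph{arbitrary} functions $u_i\in\Q$ with $\kappa(u_i)=\kappa_i$, one for each cell, and write $Y_i:=Y_{u_i}$. Define the \emph{defect} along $\Sigma_{ij}$ by
\begin{equation}\label{eq:defect}
e_{ij}:=z_{ij}-(Y_j-Y_i)=V\big(\n_{ij}-\nabla(u_j-u_i)\big)-K(u_j-u_i)X .
\end{equation}
It vanishes wherever $u_j-u_i=0$ and $\nabla(u_j-u_i)=\n_{ij}$.

\begin{proposition}\label{prop:defect}
For every such choice,
\[
\int_{M\setminus\Sigma}V|T|^2=-\int_{\Sigma^2}\frac{\det(e_{ij},e_{jl})}V .
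\]
In particular, if at each point of $\Sigma^2$ at least one of the three defects vanishes, then $T\equiv0$.
\end{proposition}

\begin{proof}
We exhibit the difference between the two determinants as the flux of a divergence-free field on the interfaces. For vector-fields $a,b$ on $M$, the field $a\star b:=\inr a\n b-\inr b\n a$ is tangent to $\Sigma_{ij}$. Direct differentiation, in which the two terms involving the second fundamental form cancel, gives
\begin{equation}\label{eq:star}
\dv_\Sigma(a\star b)=\inr a\n\dv b-\inr b\n\dv a+\inr{\nabla_ba-\nabla_ab}\n .
\end{equation}
On $\Sigma^2$ we have $\inr{a\star b}{\nu_{ij}}=\det(a,b)$.

For $u\in\Q$, we have $X\star Y_u=V\,X\star\nabla u$. By (\ref{eq:star}), (\ref{eq:XV}) and (\ref{eq:Q}),
\[
\dv_\Sigma(X\star\nabla u)=-m\inr{Y_u}\n .
\]
Since $Y_u$ is Killing, $\dv_\Sigma Y_u^\top=-m\kappa_{ij}\inr{Y_u}\n$. Consequently the field
\[
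Y_u^\top-\frac{\kappa_{ij}}V\,X\star Y_u
\]
is divergence-free on $\Sigma_{ij}$, and its conormal component on $\Sigma^2$ is $\det(z_{ij},Y_u)/V$.

Next, take $a=Y_i/V$ and $b=Y_j$. By (\ref{eq:XV}) and (\ref{eq:Killing}),
\[
\dv b=0,\qquad\dv a=\frac K{V^2}\inr{Y_i}X,\qquad\nabla_ba-\nabla_ab=\frac K{V^2}\inr{Y_i}XY_j .
\]
So by (\ref{eq:star}), the field $Y_i\star Y_j/V$ is divergence-free on $\Sigma_{ij}$ as well.

Add these two fields, taking $u=u_i+u_j$ in the first. The sum is bounded, and is unchanged when $i$ and $j$ are exchanged. Applying the divergence theorem on every interface, we obtain
\begin{equation}\label{eq:flux}
\int_{\Sigma^2}\frac1V\sum_\cyc\big(\det(z_{ij},Y_i+Y_j)+\det(Y_i,Y_j)\big)=0 .
\end{equation}
Write $y_{ij}:=Y_j-Y_i$. Since $\sum_\cyc z_{ij}=0$,
\[
\sum_\cyc\det(z_{ij},Y_i+Y_j)=-\det(z_{ij},y_{jl})-\det(y_{ij},z_{jl}),
\]
while $\sum_\cyc\det(Y_i,Y_j)=\det(y_{ij},y_{jl})$. The sum in (\ref{eq:flux}) therefore equals $\det(e_{ij},e_{jl})-\det(z_{ij},z_{jl})$, and the formula follows from Lemma \ref{lem:junction}.

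Finally, the three defects at a point of $\Sigma^2$ sum to zero. If one of them vanishes then the other two are parallel, and the determinant is zero.
\end{proof}

It remains to find a good choice of the functions $u_i$.

\begin{lemma}\label{lem:lift}
Let $O\subset M$ be an open set with $H_1(O;\R)=0$, such that each cell is either contained in $O$ or disjoint from it. Assume that $\Sigma^1\cap O$ is totally umbilic. Then the $u_i$ may be chosen so that $e_{ij}=0$ on $\Sigma_{ij}\cap O$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $O':=O\setminus\Sigma^*$. Call an admissible function a \emph{lifting} if on each cell $\Omega_i$ it locally agrees with an element $u\in\Q$ having $\kappa(u)=\kappa_i$.

Liftings exist near every point of $O'$. Near a point of $\Sigma_{ij}$, Lemma \ref{lem:umbilic} provides $q_{ij}\in\Q$ with $\kappa(q_{ij})=\kappa_j-\kappa_i$ such that $q_{ij}=0$ and $\nabla q_{ij}=\n_{ij}$ on the interface, and we use it as the difference $F_j-F_i$. Near a point of $\Sigma^2$ we must check that $q:=\sum_\cyc q_{ij}$ vanishes identically. This holds because $\kappa(q)=0$, and because $q$ and $\nabla q$ vanish at that point by (\ref{eq:120}).

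The difference of two liftings is $C^1$, and in each cell it locally belongs to the vector space $\Q_0:=\{u\in\Q:\kappa(u)=0\}$. Elements of $\Q_0$ are determined by their value and gradient at a point, so the difference is locally a single element of $\Q_0$. Continuing a lifting along loops thus defines a homomorphism from the first homology of $O'$ to $\Q_0$.

We claim that $H_1(O';\R)=0$. Working in a global chart, any polygonal loop in $O'$ bounds a polyhedral $2$-chain in $O$ with real coefficients. Since $\calH^{n-2}(\Sigma^*)=0$, almost every translate of this chain misses $\Sigma^*$. A small translate of the loop is homotopic to it in $O'$, which proves the claim.

Hence there is a lifting $F$ on all of $O'$. The cells are connected, so on each cell $\Omega_i\subset O$ it agrees with a single $u_i\in\Q$. Choose the remaining $u_i$ arbitrarily. By (\ref{eq:defect}), the defects vanish on $\Sigma^1\cap O$.
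\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alex}]
Let $O$ be the complement of the closure of the original exterior cell. Then $\Sigma^1\cap O$ is the union of the interior walls, so Lemma \ref{lem:lift} applies. At each point of $\Sigma^2$ three distinct cells of the original cluster meet, and at most one of them is the exterior. One of the three sheets is therefore an interior wall, and its defect vanishes at that point by continuity. Proposition \ref{prop:defect} gives $T\equiv0$, and Lemma \ref{lem:T0} concludes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
If the cluster is spherical, apply Lemma \ref{lem:lift} with $O=M$. All defects vanish, so $T\equiv0$ by Proposition \ref{prop:defect}. By Theorem \ref{thm:identity}, equality holds in (\ref{eq:main}).
\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

\subsection{Tunnels}

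The absence of tunnels was used only to make the lifting single-valued. Proposition \ref{prop:defect} applies whenever some family of spherical walls meets every junction and is described by one choice of the $u_i$. For example, every junction of a double bubble lies on all three interfaces. So if any one of them is connected and spherical then the double bubble is spherical, with no topological assumption. We do not know whether Theorem \ref{thm:alex} holds for all clusters with tunnels.

\subsection{Sharpness in the plane}

When $n=2$ every interface is spherical, so (\ref{eq:main}) is always an identity. For the double bubble in $\R^2$ formed from two unit discs, both sides equal $\sqrt3$. A regular hexagon has $P^2/|\Omega_i|=8\sqrt3$, and the honeycomb has two vertices per cell. Large pieces of the honeycomb, closed off by circular arcs, therefore show that the constant in Corollary \ref{cor:size} cannot be improved when $n=2$.

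\subsection{The hyperbolic multi-bubble conjecture}

By Theorem \ref{thm:main}, a minimizing cluster in $\HH^n$ is spherical exactly when its junctions are as large as (\ref{eq:main}) allows. Proving sphericity in this way requires a matching lower bound on $\int_{\Sigma^2}V$ for minimizers with $k\le n+1$. We have not been able to obtain such a bound.

\end{document}
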